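\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{{\bf 1}}
\newcommand{\cc}{{\bf c}}
\newcommand{\z}{{\bf z}}
\DeclareMathOperator{\SLE}{SLE}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}
\newtheorem{thm}{Theorem}
\newtheorem{Thm}[thm]{Theorem}
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Lem}[thm]{Lemma}

\title{Commuting SLEs and the twisted free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study systems of commuting $\SLE_\kappa$'s, $\kappa\leq4$, in which some links carry
bundles of order $n$ curves, any two bundles being separated by a single curve. For large
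$n$ the curves follow the trajectories of a quadratic differential $q$. We prove that the
fluctuations around this limit are given by the odd free field on the double cover
associated with $\sqrt q$. The planar arrangement of the bundles is arbitrary, so that $q$
may have zeros of odd order. The convergence holds in measure with respect to the positions
of the marked points. For every position, it holds for a space of test functions of finite
codimension.
\end{abstract}

Boundary conditions can force a critical planar model to have several macroscopic
interfaces. Dub\'edat \cite{D} showed that their joint law is constrained by commutation
relations, and is encoded by a partition function. He also considered a bundle of $k$
curves with common endpoints. Its restriction exponent grows like $k^2/\kappa$.

The Coulomb gas picture explains this quadratic growth. Interfaces should behave like level
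lines of a height function with Gaussian action $\frac\pi\kappa\int|\nabla\cdot|^2$. For
parallel curves, the couplings of SLE with the free field \cite{D2,MS1} give a meaning to
this. But interfaces are not oriented. When three bundles meet, there is no consistent way
to make the height increase across each of them, and these couplings do not apply. The
question is what remains of the free field in that case.

This article answers it for the following systems. Take a planar link pattern in the disk,
and replace some links by bundles of $nt_j+O(1)$ curves, any two bundles being separated by
an ordinary link. The numbers $t_j$ and the endpoints determine a quadratic differential
$q$, which cuts the disk into one strip per bundle. In the $j$-th strip, let $N(z)$ count
the curves of the $j$-th bundle on one side of $z$. We prove (Theorem \ref{main}) that,
without any rescaling,
$$N-\E N\longrightarrow\text{centered Gaussian field with covariance }\frac\kappa{2\pi}\,G,$$
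where $G$ is the Dirichlet Green function for \emph{odd} functions on the double cover
defined by $\sqrt q$. This field changes sign around a point where three bundles meet. In
particular, neither the curves that separate the bundles nor the zeros of $q$ carry
additional fluctuations.

The statement has one restriction. We obtain the convergence for all positions of the
marked points outside a set whose measure tends to zero. At a prescribed position, we
obtain it only after imposing finitely many linear conditions on the test function. We
expect that the exceptional set is empty, but do not prove it.

The proof rests on conformal invariance. Changing the complex structure inside the strips
tilts the law of the curves by a linear statistic. There are infinitely many such
deformations, but the partition function only depends on finitely many moduli. Deformations
that preserve the moduli therefore give exact identities, and these force Gaussian
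behaviour. Each of the remaining directions can be realized by a deformation that hardly
moves the limit shape. This makes the free energy almost convex in the moduli, and
convexity shows that the corresponding statistics do not fluctuate, at most points.

Multiple SLEs with a fixed number of curves are now well understood: see
\cite{KL,PW,Z} for their construction, \cite{CHW,HW} for the classification of commutation
relations, and \cite{HPW,KPS} for fused endpoints. For a growing number of curves, laws of
large numbers for the Loewner flow of parallel curves are proved in \cite{MHS,HK}, and
\cite{KK} couples this flow with a free field. We know of no earlier fluctuation result in
the presence of branching. The limit shape and the case of one bundle are treated below as
tools. Our theorem is an analogue of the Kenyon--Okounkov picture for random tilings
\cite{KO,Ken,BGG}; twisted free fields appear in a related role in \cite{Lup}. Computing a
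Laplace transform by deforming the model goes back to Johansson \cite{J}. Deducing
self-averaging at most parameters from convexity is a device from spin glass theory
\cite{GG}.

The plan is as follows. After defining the model and the limiting field, we express the law
of the separating curves in terms of a Dirichlet energy and prove a priori estimates. We
then deform the complex structure, first at fixed moduli and then in the remaining
directions. The case of one bundle is treated next. The last section puts the pieces
together.

\section{Introduction and notations}

Fix $\kappa\in(0,4]$, and let
$$h_k=\frac{k(2k+4-\kappa)}{2\kappa},\qquad \cc=\frac{(6-\kappa)(3\kappa-8)}{2\kappa},
\qquad \vartheta=1-\frac\kappa4 .$$
Let $R$ be simply connected, with analytic boundary near $z$ and $z'$. Set
$H_R(z,z')=|\phi'(z)\phi'(z')|/|\phi(z)-\phi(z')|^2$, where $\phi$ maps $R$ onto $\H$. This
increases with $R$. Let $Q_R$ be $H_R^{h_1}$ times the law of $\SLE_\kappa$ in $(R,z,z')$.
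If $R'\subset R$ is simply connected and agrees with $R$ near $z,z'$, then \cite{LSW,LW}
\begin{equation}\label{restr}
\ind_{\gamma\subset R'}\,dQ_R=\exp\big(-\tfrac\cc2\,m_R(\gamma,R\setminus R')\big)\,dQ_{R'},
\end{equation}
where $m_R(K,K')$ is the mass of Brownian loops in $R$ that meet $K$ and $K'$.

Let $\mc L$ be a planar link pattern in the unit disk $\U$. The measure $Q_{\mc L}$ is
obtained by drawing the curves one at a time, each according to $Q_R$ in the relevant
component $R$ of the complement of the previous ones. The order is irrelevant
\cite{KL,Z}. Hence the conformally invariant measure
$\hat Q=Q_{\mc L}/\prod_{\mc L}H_\U^{h_1}$ has mass at most 1, and its marginal on any one
curve is bounded by the law of $\SLE_\kappa$ in $\U$. We write $\gamma$ for the union of
the curves. We shall use the following form of (\ref{restr}), see \cite{Law,JL}. If
$K\subset\overline\U$ is a finite union of closed Jordan domains containing no marked
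point, then
\begin{equation}\label{restr2}
\ind_{\gamma\cap K=\varnothing}\exp\big(\tfrac\cc2\,m_\U(\gamma,K)\big)\,dQ_{\mc L}
\end{equation}
depends only on the Riemann surface $\U\setminus K$ and on local coordinates at the marked
points.

{\bf Bundles.} A $k$-bundle in $(R,z,z')$ consists of $k$ simple curves from $z$ to $z'$,
disjoint except at their endpoints and numbered from right to left. For each $i$, the
$i$-th curve is an $\SLE_\kappa(2(k-i);2(i-1))$, with force points immediately to the left
and to the right of $z$. Given this curve, the others form independent bundles on its two
sides. Such a system exists, as a family of flow lines or level lines of a free field
\cite{MS1,WW}. It is the system of \cite[Section 8]{D}, with partition function
$H_R^{h_k}$.

{\bf The model.} Fix a planar link pattern in $\U$ with distinct endpoints. Declare $m$ of
its links $(p_j^-,p_j^+)$ to be \emph{thick}. The other links are \emph{thin}, and form a
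pattern $\mc L\neq\varnothing$. We assume that any two thick links are separated by a thin
one. Fix $t_1,\dots,t_m>0$, and integers $k_j=k_j(n)$ such that $k_j-nt_j$ is bounded.

For a system $\gamma$ of thin curves, let $R_j$ be the component of $\U\setminus\gamma$
adjacent to $p_j^\pm$. These components are distinct. Under $\P=\P_n$, the law of $\gamma$
is proportional to
$$\prod_jH_{R_j}(p_j^-,p_j^+)^{h_{k_j}}\,Q_{\mc L}(d\gamma).$$
Thus the thin curves are commuting SLEs, with spectator weights $h_{k_j}$ as in
\cite[Section 4]{D}. Given $\gamma$, we draw independent $k_j$-bundles in the domains
$(R_j,p_j^-,p_j^+)$. Let $N_j(z)$ be the number of curves of the $j$-th bundle that have
$z$ on their left.

The marked points define a point $\z$ in a moduli space $\mc M$. Its dimension $d$ is the
number of marked points minus 3. Constants $c,C>0$ may depend on the above data, but not on
$n$. The arguments $p_j^\pm$ of $H$ will be omitted.

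\section{Strips and the twisted field}

We use a classical result on extremal decompositions; see \cite{Sol}, or apply \cite{GW} to
the double of $\U$. There is a quadratic differential $q$ on $\overline\U$, holomorphic
except for double poles at the points $p_j^\pm$, for which the circle is horizontal and
the following holds. The circle and the critical trajectories form a finite graph $\Gamma$
of analytic arcs, and $\U\setminus\Gamma$ consists of $m$ \emph{strips} $S_j$. Each $S_j$
has a conformal coordinate
$$w=x+iy\in\R\times(0,t_j),\qquad q=dw^2,$$
with $x\to\pm\infty$ at $p_j^\pm$. Gradients and integrals are taken in these coordinates.
Since $q$ has no pole in $\U$, the two sides of an interior edge of $\Gamma$ belong to
different strips.

Let $T$ be the tree dual to the thick links, the $j$-th edge being identified with
$[0,t_j]$. Let $u^*$ be the continuous map to $T$ which equals $y$ on $S_j$. It sends the
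part of $\Gamma$ lying in a face of the thick pattern, which is a tree, to the
corresponding vertex.

Consider the double cover of $\U$ on which $\sqrt q$ is single valued. The forms $dx,dy$
are odd forms on this cover. We identify $S_j$ with its lift on which $\sqrt q=dw$. Let
$\mc H$ be the Hilbert space of odd functions that vanish on the circle, with norm
$\int_\U|\nabla f|^2$. Smooth functions supported away from the circle and from the zeros
of $q$ are dense in $\mc H$. There is an orthogonal decomposition
$$\mc H=\mc H_S\oplus\mc H_\Gamma,$$
where $\mc H_S=\bigoplus_jW_0^{1,2}(S_j)$ and the elements of $\mc H_\Gamma$ are harmonic in
the strips. For a vector field $Y$ on the strips, let $PY$, $P_SY$, $P_\Gamma Y$ be its
$L^2$ projections on the gradients of these three spaces. The corresponding Green kernels
satisfy $G=G_S+G_\Gamma$. For instance,
$$(\omega,G\omega)=\sup_{f\in\mc H}\frac{(\int f\omega)^2}{\int|\nabla f|^2}.$$

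{\bf Nested bundles.} If $T$ is a path, then $u^*$ is an ordinary harmonic function and $q$
is a square. With suitable orientations, $G$ is the Green function of $\U$.

{\bf The tripod.} Take three thick links with equal $t_j$ and endpoints
$e^{i(2\pi j/3\pm\beta)}$, where $0<\beta<\pi/3$. Then
$$q=-c\,\frac{z(z^3+1)^2}{(z^6-2z^3\cos3\beta+1)^2}\,dz^2,$$
and the strips are three sectors. In the coordinate $\zeta=\sqrt z$ on the cover,
$$G=\frac1{2\pi}\log\left|\frac{(\zeta+\zeta')(1-\zeta\overline{\zeta'})}
{(\zeta-\zeta')(1+\zeta\overline{\zeta'})}\right|.$$

\section{Energy}

\subsection{The excess energy}

A \emph{conductance} is a smooth field $\Lambda$ of positive symmetric matrices with
determinant 1, equal to $I$ near the marked points. It defines a complex structure on the
disk, with Dirichlet integrand $|\nabla u|_\Lambda^2=\Lambda\nabla u\cdot\nabla u$. Objects
computed in this structure carry a superscript $\Lambda$.

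Let $\mc A$ be the set of continuous, locally $W^{1,2}$ maps
$u:\overline\U\setminus\{p_j^\pm\}\to T$ that agree with $u^*$ on the circle and are, near
each $p_j^\pm$, harmonic functions with values in the $j$-th edge. Write $u_j\in[0,t_j]$
for the projection of $u$ on the $j$-th edge, and $|\nabla u|^2=\sum_j|\nabla u_j|^2$. Set
$$\mc E_\Lambda(u)=\int\big(|\nabla u|_\Lambda^2-1\big)\,dx\,dy,\qquad \mc E=\mc E_I .$$
The integral converges, since $u_j-y$ decays exponentially in the ends of $S_j$.

Given $\gamma$, map $R_j$ onto $\R\times(0,t_j)$, sending $p_j^\pm$ to $\pm\infty$. Let
$u^\gamma\in\mc A$ be the imaginary part of this map on $R_j$, and be locally constant
outside the $R_j$'s. Expanding the conformal maps at $p_j^\pm$ gives
$$\Delta(\gamma):=\sum_jt_j^2\log\frac{H_{S_j}}{H_{R_j}}=\pi\,\mc E(u^\gamma).$$
Let $\beta_j=h_{k_j}-n^2t_j^2/\kappa=O(n)$. The law of $\gamma$ is
\begin{equation}\label{law}
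\P(d\gamma)=e^{-F_n(\z)}\,e^{-n^2\Delta(\gamma)/\kappa}\,
\prod_j\Big(\frac{H_{R_j}}{H_\U}\Big)^{\beta_j}\hat Q(d\gamma).
\end{equation}
This defines the \emph{free energy} $F_n$. All factors are conformally invariant, so $F_n$
is a Borel function on $\mc M$.

The next lemma is the length-area method. On a vertical trajectory $\ell$ that avoids the
zeros of $q$, we use $y$ for arc length.

\begin{Lem}\label{LA}
Let $u\in\mc A$.
\begin{enumerate}
\item Let $\eta$ be a smooth closed odd 1-form that vanishes near the zeros and poles of
$q$, with $|\eta|<1$. Then
\begin{equation}\label{dual}
\mc E_\Lambda(u)\geq\int\big(1+2\eta_x-|dx+\eta|^2_\Lambda\big).
\end{equation}
\item The map $u^*$ sends $\ell$ isometrically to a segment of $T$. If $\bar u$ is the
projection of $u|_\ell$ on this segment, then
\begin{equation}\label{stab}
\mc E(u)\geq\int|\partial_xu|^2+(\partial_y\bar u-1)^2 .
\end{equation}
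Moreover, $\int_K|\nabla u|^2\leq C_K(1+\mc E(u))$ for each compact $K$ without poles.
\end{enumerate}
\end{Lem}

\begin{proof}
The leaves of $\sigma=dx+\eta$ are transverse to the horizontal trajectories. Along a leaf
that avoids the zeros, $u^*$ is locally injective, so it traces a geodesic of $T$. Such a
leaf thus has finite length, and both its ends are on the circle. The map $u$ has the same
values at these ends, so its length along the leaf is at least that of $u^*$. Integrating
over the leaves, we get $\int|\sigma\wedge du|\geq\int(1+\eta_x)$, where both integrals are
truncated at a large value of $|x|$. Since
$2|\sigma\wedge du|\leq|\sigma|_\Lambda^2+|du|_\Lambda^2$, this gives (\ref{dual}).

For $\eta=0$, we have $\int_\ell(\partial_y\bar u-1)=0$ and
$|\partial_y\bar u|\leq|\partial_yu|$. Hence
$\int_\ell(|\partial_yu|^2-1)\geq\int_\ell(\partial_y\bar u-1)^2\geq0$. Both remaining claims
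follow by integration over $\ell$.
\end{proof}

In particular $u^*$ minimizes $\mc E$, and $\Delta\geq0$. The same holds in the structure
$\Lambda$, so that
$$\Delta^\Lambda(\gamma)=\pi\big(\mc E_\Lambda(u^{\gamma,\Lambda})-\min\mc E_\Lambda\big)\geq0.$$
Suppose that $\Lambda-I$ is supported in a fixed compact set, and is bounded by a small
number $s$. Lemma \ref{LA} gives $|\mc E_\Lambda(u)-\mc E(u)|\leq Cs(1+\mc E(u))$. By the
Dirichlet principle in each $R_j$,
\begin{equation}\label{crude}
\tfrac12\Delta-Cs\leq\Delta^\Lambda\leq2\Delta+Cs .
\end{equation}
Also $0\leq\log(H_\U/H_{R_j})\leq C(1+\Delta)$, and likewise in the structure $\Lambda$.

\subsection{Second variation}

Let $L$ be a large number, to be fixed in Proposition \ref{apriori}. The \emph{ends} are
the closed half-strips $\{|x|\geq L,\ 0\leq y\leq t_j\}$. Their horizontal sides are arcs of
the circle without marked points. A compact set is \emph{admissible} if it is contained in
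the union of the strips and of the sets $\{|x|>L,\ 0\leq y\leq t_j\}$. On the closure of
$S_j$, write $v=u_j^\gamma-y$.

\begin{Lem}\label{rigid}
Let $K$ be admissible. If $\Delta$ is small enough and $\gamma$ avoids the ends, then
$\gamma\cap K=\varnothing$ and $K\cap S_j\subset R_j$. Moreover $v$ is harmonic near $K$,
vanishes on the circle there, and satisfies $\|v\|_{C^2(K)}\leq C\sqrt\Delta$. If
$K\subset\bigcup_j S_j$, the condition on the ends is not needed.
\end{Lem}

\begin{proof}
On each vertical trajectory, $|v|\leq|\bar u-y|$. So (\ref{stab}) gives
$\int v^2\leq C\Delta$. Consider the region $\{\delta<y<t_j-\delta\}$. Inside $R_j$, we have
$\partial_yv=\partial_y\bar u-1$. Outside $R_j$, we have $|\nabla v|=1$ almost everywhere and
$|v|\geq\delta$. Hence the squared $W^{1,2}$ norm of $v$ on this region is at most
$C_\delta\Delta$.

Suppose that a point with $2\delta\leq y\leq t_j-2\delta$ is not in $R_j$. The complement of
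$R_j$ is connected to the circle, so $|v|\geq\delta$ on a continuum of diameter at least
$\delta/2$ in the region. Such a continuum has capacity bounded below, which forces
$\Delta\geq c_\delta$. This proves the inclusions. The $C^2$ bound follows from the $L^2$
bound, using reflection in the ends.
\end{proof}

Let $Y=(Y_1,Y_2)$ be a smooth vector field with admissible support. Define
$$A_Y=\begin{pmatrix}-Y_2&Y_1\\ Y_1&Y_2\end{pmatrix},\qquad\text{so that } A_Y\nabla y=Y.$$

\begin{Lem}\label{exp}
Let $\Lambda=\Lambda(s)=I+sA_Y+O(s^2)$ be conductances, equal to $I$ outside an admissible
set $K$. As $s\to0$ and $\Delta\to0$, uniformly over $\gamma$ avoiding the ends,
\begin{align}
\frac{\Delta^\Lambda-\Delta}\pi&=2s\int Y\cdot\nabla v+s^2\|P_\Gamma Y\|^2
+O\big(|s|\sup_K|\nabla v|^2\big)+o(s^2),\label{e1}\\
\log\frac{H^\Lambda_{R_j}}{H^\Lambda_\U}&=\log\frac{H_{R_j}}{H_\U}+s\,c_j(Y)+o(s),\qquad
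\frac{d\hat Q^\Lambda}{d\hat Q}=1+o(1),\label{e2}
\end{align}
where the $c_j$ are linear forms that do not depend on $\gamma$.
\end{Lem}

\begin{proof}
Write $B=\Lambda-I$. We first show that
\begin{equation}\label{emin}
\min\mc E_\Lambda=\int B_{yy}-s^2\|PY\|^2+o(s^2).
\end{equation}
Let $f\in\mc H$ be smooth and supported away from the circle and the zeros. For small $s$,
the expression $u^*+sf$ defines an element of $\mc A$: near an interior edge of $\Gamma$, we
identify the two relevant edges of $T$ with an interval. Since $\int dx\wedge df=0$, its
energy is
$$\int B_{yy}+s^2\int\big(2Y\cdot\nabla f+|\nabla f|^2\big)+O(s^3).$$
Optimizing over $f$ gives the upper bound in (\ref{emin}).

For the lower bound, apply (\ref{dual}) to $s\eta$. As $\det\Lambda=1$, we have
$B_{xx}+B_{yy}=s^2|Y|^2+O(s^3)$. With $Y^\perp=(-Y_2,Y_1)$, we get
$$\min\mc E_\Lambda\geq\int B_{yy}-s^2\|Y\|^2
-s^2\int\big(2Y^\perp\cdot\eta+|\eta|^2\big)+O(s^3).$$
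The field $(Y-PY)^\perp$ is a closed odd form in $L^2$. It is a limit of smooth closed odd
forms vanishing near the zeros and poles, since points have zero capacity. So the last
integral can be made arbitrarily close to $-\|Y-PY\|^2$. This proves (\ref{emin}).

Next, the Dirichlet principle in $R_j$ gives
\begin{equation}\label{efix}
\frac{t_j^2}\pi\log\frac{H_{R_j}}{H^\Lambda_{R_j}}=\int_{R_j}B\nabla u^\gamma\cdot\nabla u^\gamma
-s^2\|P_{R_j}(A_Y\nabla u^\gamma)\|^2+O(s^3),
\end{equation}
where $P_{R_j}$ projects on the gradients of $W^{1,2}_0(R_j)$. By Lemma \ref{rigid}, as
$\Delta\to0$ the uniformizing map of $R_j$ converges to $w$ near $K$, up to a translation.
So the Green function of $R_j$ converges to that of $S_j$ there, and the sum over $j$ of the
squared norms in (\ref{efix}) tends to $\|P_SY\|^2$. Now write
$\nabla u^\gamma=\nabla y+\nabla v$, sum over $j$ and subtract (\ref{emin}). This gives
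(\ref{e1}). The first part of (\ref{e2}) follows from (\ref{efix}) and the same formula for
$\U$.

Finally, let $K'$ be a larger admissible set as in (\ref{restr2}). Let
$\psi:(\U,\Lambda)\to\U$ be a uniformizing map that tends to the identity. By
(\ref{restr2}),
$$\frac{d\hat Q^\Lambda}{d\hat Q}=(1+o(1))\exp\Big(\tfrac\cc2\big(m_\U(\gamma,K')
-m_\U(\psi\gamma,\psi K')\big)\Big).$$
The distance from $\gamma$ to $K'$ is bounded below. The loop mass is then bounded. It is
uniformly continuous for the Hausdorff distance, by the Beurling estimate, because
$\gamma\cup\partial\U$ is connected. The claim follows.
\end{proof}

\section{A priori estimates}

We need the correct order of magnitude of $\Delta$. The first step is a bound on the cost
of confining an SLE.

\begin{Lem}\label{tube}
In the situation of (\ref{restr}), map $(R',z,z')$ to $(\H,0,\infty)$. Suppose that the
image of $\partial R'\setminus\partial R$ lies in two compact intervals $I_\pm\subset\R_\pm$
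that do not contain $0$. Let $r_\pm\in(0,1)$ be the ratio of the endpoints of $I_\pm$. Then
$Q_R(\gamma\subset R')\geq H_{R'}^{h_1}(r_-r_+)^C$, where $C$ depends only on $\kappa$.
\end{Lem}

\begin{proof}
Run an $\SLE_\kappa$ in $\H$, with driving process $W$. Let $a_\pm>b_\pm$ be the inverse
distances from $W_t$ to the images of the endpoints of $I_\pm$ under the Loewner flow. Set
$\ell_\pm=a_\pm-b_\pm$ and $r_\pm=b_\pm/a_\pm$.

By \cite{LSW,LW}, the loop mass in (\ref{restr}) is a constant times $\int\nu_t\,dt$. Here
$\nu_t$ is the half-plane capacity of the remaining part of $R\setminus R'$, in a
uniformization of the slit domain that sends the tip to infinity. The hydrodynamic map
that removes this hull sends its boundary into two intervals of lengths $\ell_\pm$. So
$\nu_t$ is at most $(\ell_++\ell_-)/\pi$ times the height of the hull, and that height is at
most $\sqrt{2\nu_t}$. Hence $\nu_t\leq C(\ell_+^2+\ell_-^2)$. It is thus enough to bound
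$\E\exp(-J\int(\ell_+^2+\ell_-^2))$ from below, for a constant $J$.

Let
$$\varrho=\frac{(a_++a_-)(b_++b_-)}{(a_++b_-)(a_-+b_+)}\in[r_+,1].$$
It\^o's formula gives
$$d\log r_\pm=\mp\ell_\pm\,dW+\big(2-\tfrac\kappa2\big)(a_\pm^2-b_\pm^2)\,dt,\qquad
d\log\varrho=2\ell_+\ell_-\,dt .$$
If $\kappa b^2/2=J$ and $b>0$, then
$(r_+r_-)^b\varrho^J\exp(-J\int_0^t(\ell_+^2+\ell_-^2))$ is a submartingale bounded by 1.
Letting $t\to\infty$ proves the lemma.
\end{proof}

\begin{Prop}\label{apriori}
We have $|F_n(\z)|\leq Cn$. One can choose $C_0$ and $L$ so that, for large $n$, the
following holds with probability at least $1-e^{-n}$: $\Delta\leq C_0/n$, and $\gamma$ does
not meet any of the half-strips $\{|x|\geq L-1\}$.
\end{Prop}

\begin{proof}
The endpoints of a thin link lie in the same face of the thick pattern. The part of
$\Gamma$ in that face is a finite tree of analytic arcs, which meet at positive angles. So
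the pattern $\mc L$ can be drawn in disjoint simply connected tubes, of Euclidean width
$c/n$ and bounded length, that stay within distance $1/n$ of $\Gamma$ and at a fixed
distance from the poles. Each tube can be taken to contain half-disks of radius $c/n$ at
its two endpoints.

These half-disks are joined by a chain of $O(n)$ overlapping disks in the tube. By Koebe's
theorem, $H_{R'}$ and $r_\pm$ in Lemma \ref{tube} are at least $e^{-Cn}$. Drawing the curves
one at a time, we see that the event that they stay in their tubes has $\hat Q$-mass at
least $e^{-Cn}$.

On this event, $R_j$ contains $S_j$ minus two boundary layers of width $C/n$ and bounded
length. Use as a test function
$$\tfrac{t_j}2+\big(y-\tfrac{t_j}2\big)\big(1+\tfrac Cn\xi(x)\big),$$
truncated to $[0,t_j]$, where $\xi$ is a fixed cutoff. This shows that $\Delta\leq C/n$.
Hence $F_n\geq-Cn$. Since $\hat Q$ has mass at most 1, (\ref{law}) now gives $F_n\leq Cn$
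and, for large $n$,
\begin{equation}\label{dens}
d\P/d\hat Q\leq\exp\big(Cn-n^2\Delta/2\kappa\big).
\end{equation}
This proves the bound on $\Delta$.

Consider now one thin curve $\gamma_e$, and the part $\{x\geq L_0\}$ of a strip $S_j$; the
other direction is similar. Choose $L_0$ so that the sides of this half-strip are arcs of
the circle without marked points. For $x\geq L_0$, let $\mu(x)$ be the largest distance to
the nearer side among the points of $\gamma_e$ with abscissa $x$, or $0$ if there are none.
On $\gamma_e$, $u_j^\gamma$ equals $0$ or $t_j$. So (\ref{stab}) gives
$\Delta\geq\pi\int\mu(x)\,dx$. By (\ref{dens}), it suffices to estimate the expectation of
$\exp(-\pi n^2\int\mu/2\kappa)$ on the event that $\gamma_e$ reaches $x=L-1$, when $\gamma_e$
is an ordinary SLE in $\U$.

Let $\delta=M/n$ and $x_i=L_0+iJ\delta$. Let $\tau_i$ be the hitting time of the line
$x=x_i+\delta$. Let $E_i$ be the event that, between $\tau_{i-1}$ and $\tau_i$, the curve
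comes within $2\delta$ of one of the two boundary points with abscissa $x_i$. At time
$\tau_{i-1}$, the half-disks of radius $(J-1)\delta$ around these points are unexplored, and
do not contain the target. By the boundary estimate for SLE \cite{AK} and Koebe's theorem,
the conditional probability of $E_i$ is at most $1/4$ if $J$ is large.

If $\tau_i<\infty$ and $E_i$ fails, then $\mu\geq\delta$ on $[x_i,x_i+\delta]$. This interval
then contributes a factor at most $\exp(-\pi M^2/2\kappa)$, which is less than $1/4$ if $M$
is large. Each step therefore costs at least a factor $1/2$. There are at least
$cn(L-1-L_0)-1$ steps. For large $L$, this beats the factor $e^{Cn}$ in (\ref{dens}).
\end{proof}

From now on $L$ is fixed. Let $\mc G$ be the event that $\Delta\leq2C_0/n$ and that $\gamma$
avoids the ends. Set
$$\varphi=nv=n(u_j^\gamma-y).$$
By Lemma \ref{rigid}, $\|\varphi\|_{C^2(K)}\leq C_K\sqrt n$ on $\mc G$, for each admissible
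$K$ and large $n$.

\section{Deformations of the complex structure}

Uniformizing a conductance gives a point of $\mc M$, which depends smoothly on parameters
\cite{AB}. Let $\tau(Y)$ be the derivative of this point in the direction $A_Y$. We say
that $Y$ is \emph{neutral} if $\tau(Y)=0$. Recall the description of the cotangent space of
$\mc M$. For each nonzero linear form $\xi$ on the tangent space, there is a nonzero
quadratic differential $r$, holomorphic in $\U$, such that
$$\xi(\tau(Y))=\re\int(A_{xx}+iA_{xy})\,r,\qquad A=A_Y .$$

The next lemma says that any change of the moduli can be obtained at almost no cost in
variance.

\begin{Lem}\label{dense}
For each tangent vector $e$ to $\mc M$ at $\z$ and each $\eps>0$, there is a smooth $Y$,
compactly supported in the strips, with $\tau(Y)=e$ and $\|P_\Gamma Y\|\leq\eps$.
\end{Lem}

\begin{proof}
We show that $Y\mapsto(\tau(Y),P_\Gamma Y)$ has dense range. Suppose that a linear form
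$\xi$ and a function $f\in\mc H_\Gamma$ satisfy $\xi(\tau(Y))+\int Y\cdot\nabla f=0$ for all
$Y$. We have
$$Y\cdot\nabla f=4\re\big((A_{xx}+iA_{xy})\,\partial y\,\partial f\big).$$
So $\partial f$ is a constant multiple of $r/\sqrt q$ on the strips, and hence almost
everywhere. This form is holomorphic on the cover, away from the zeros of $q$. Thus $f$ is
harmonic away from these zeros, and is orthogonal to a dense subspace of $\mc H$. So $f=0$,
and then $r=0$ and $\xi=0$.

In particular, $\tau$ is onto. We approximate $(e,0)$, and then correct the first
coordinate by small multiples of $d$ fixed fields.
\end{proof}

Let $Y$ have admissible support, and let $\z(s)$ be a smooth path in $\mc M$ with
$\z(0)=\z$ and $\z'(0)=\tau(Y)$. Since $\tau$ is onto, the implicit function theorem
provides conductances $\Lambda(s)=I+sA_Y+O(s^2)$, equal to $I$ outside an admissible set,
whose modulus is exactly $\z(s)$. Define, linearly in $Y$,
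$$X_Y=-\frac{2\pi}\kappa\int Y\cdot\nabla\varphi+\sum_j\frac{\beta_j}n\,c_j(Y).$$
The last sum is deterministic and bounded.

\begin{Prop}\label{laplace}
For each $\theta\in\R$,
\begin{equation}\label{master}
\log\E\big(e^{\theta X_Y}\,|\,\mc G\big)\leq\frac\pi\kappa\,\theta^2\|P_\Gamma Y\|^2
+F_n(\z(\theta/n))-F_n(\z)+o(1).
\end{equation}
If $Y$ is neutral, then
$\log\E(e^{\theta X_Y}|\mc G)\to\frac\pi\kappa\theta^2\|P_\Gamma Y\|^2$.
\end{Prop}

\begin{proof}
Let $\Lambda=\Lambda(\theta/n)$, and compare (\ref{law}) in the two complex structures. Set
$\rho=n^{-1}\sup_K|\nabla\varphi|^2$, where $K$ contains the support of $\Lambda-I$. By
Lemma \ref{exp},
\begin{equation}\label{exact}
e^{F_n(\z(\theta/n))-F_n(\z)}\,\P^\Lambda(\mc G)=
\E\Big(\ind_{\mc G}\exp\big(\theta X_Y-\tfrac\pi\kappa\theta^2\|P_\Gamma Y\|^2+O(\rho)+o(1)\big)\Big).
\end{equation}

If $Y$ is neutral, take $\z(s)=\z$. We claim that $\P^\Lambda(\mc G)\to1$ in that case.
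There is a conformal map $\psi:(\U,\Lambda)\to\U$ that fixes all marked points, and tends to
the identity. It sends $\P^\Lambda$ to $\P$. By Proposition \ref{apriori}, with high
$\P^\Lambda$-probability, $\Delta^\Lambda\leq C_0/n$ and $\gamma$ avoids the ends. Then
$\Delta=O(1/n)$ by (\ref{crude}), and $\Delta-\Delta^\Lambda=O(n^{-3/2})$ by (\ref{e1}). This
proves the claim.

It remains to remove the term $O(\rho)$. We proceed in three steps.

First, $\rho$ is bounded on $\mc G$. So (\ref{exact}) shows that, for neutral $Y$ and every
$\theta$,
\begin{equation}\label{tight}
\sup_n\E\big(\ind_{\mc G}\,e^{\theta X_Y}\big)<\infty .
\end{equation}

Second, suppose that $\|P_\Gamma Y\|\leq\eps$. Apply (\ref{e1}) with $\Lambda=\exp(sA_Y)$
and $s=\pm1/(\eps\sqrt n)$. Since $\Delta^\Lambda\geq0$ and $\Delta\leq2C_0/n$, we get on
$\mc G$, for large $n$,
\begin{equation}\label{small}
\Big|\int Y\cdot\nabla\varphi\Big|\leq C\eps\sqrt n,
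\end{equation}
with $C$ independent of $Y$ and $\eps$. By Lemma \ref{dense}, every $Y$ is the sum of a
neutral field and a field with $\|P_\Gamma\cdot\|\leq\eps$. Combining (\ref{tight}) and
(\ref{small}), we obtain, for all $Y$, all $\delta,M>0$ and large $n$,
$$\P\Big(\mc G,\ \Big|\int Y\cdot\nabla\varphi\Big|>\delta\sqrt n\Big)\leq e^{-M\sqrt n}.$$

Third, on $\mc G$ the functions $\varphi/\sqrt n$ lie in a compact family of harmonic
functions near $K$. So for each $\delta'>0$, there are finitely many fields $Y$ and a number
$\delta>0$ such that $\rho>\delta'$ implies $|\int Y\cdot\nabla\varphi|>\delta\sqrt n$ for one
of them. Thus $\P(\mc G,\rho>\delta')\leq e^{-M\sqrt n}$ for every $M$ and large $n$.

Since $|X_Y|\leq C\sqrt n$ on $\mc G$, the event $\{\rho>\delta'\}$ makes a negligible
relative contribution to the expectation in (\ref{exact}), with or without the term
$O(\rho)$. As $\delta'$ is arbitrary, this term can be dropped. Both assertions follow,
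using $\P^\Lambda(\mc G)\leq1$ for the first.
\end{proof}

\section{The residual moduli}

Neutral statistics are now known to be Gaussian. This leaves $d$ directions, which we
control through the second differences of the free energy.

\begin{Prop}\label{generic}
There are Borel functions $\delta_n\geq0$ on $\mc M$, tending to $0$ in Lebesgue measure on
compact sets, with the following property. Let $\z\in\mc M$, and let $n\to\infty$ along a
sequence for which $\delta_n(\z)\to0$. Then, for each $Y$ with admissible support, the
variable $\int Y\cdot\nabla\varphi$, conditioned on $\mc G$ and centered, has bounded
variance and converges in law to $\mc N(0,\frac\kappa{2\pi}\|P_\Gamma Y\|^2)$. For neutral
$Y$, this holds along the full sequence.
\end{Prop}

\begin{proof}
The neutral case is Proposition \ref{laplace}. For the rest, it suffices to work in a chart
around a given point of $\mc M$, since countably many charts cover $\mc M$. Choose
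$Y_1,\dots,Y_d$, supported in a compact subset $K$ of the strips at this point, such that
the $\tau(Y_i)$ form a basis. The conductances $\Lambda(\zeta)=\exp(\sum\zeta_iA_{Y_i})$, for
$\zeta$ near $0\in\R^d$, give a chart. Define
$$D_n^i(\zeta)=F_n(\zeta+e_i/n)+F_n(\zeta-e_i/n)-2F_n(\zeta),\qquad\delta_n=\max_i|D_n^i|,$$
where $(e_i)$ is the standard basis.

{\bf Convexity.} Fix $\zeta$, and take it as the base point. By Lemma \ref{dense}, there is
$Y_i'$ with $\tau(Y_i')=e_i$ and $\|P_\Gamma Y_i'\|\leq\eps$. Let $X=X_{Y_i'}$. Add the
inequalities (\ref{master}) for $\theta=\pm1$, along the path $\zeta+se_i$. For an
independent copy $X'$, we have
$\E e^X\,\E e^{-X}=\E\cosh(X-X')\geq1+\Var X$. Hence
\begin{equation}\label{var}
\log\big(1+\Var(X|\mc G)\big)\leq D_n^i(\zeta)+C\eps^2+o(1).
\end{equation}
In particular $\liminf_nD_n^i(\zeta)\geq0$, at every $\zeta$.

{\bf Uniform bounds.} We claim that, on a small ball and for large $n$, we have
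$|F_n|\leq Cn^2$ and $D_n^i\geq-C$.

Let $\Delta$ refer to $\zeta=0$, and let $\mc B=\{\Delta\leq c_0\}$. Choose $c_0$ so small
that $\gamma$ avoids a fixed neighbourhood of $K$ on $\mc B$. By (\ref{restr2}), the
measures $\hat Q^{\Lambda(\zeta)}$ are uniformly comparable on $\mc B$. The tubes of
Proposition \ref{apriori} and (\ref{crude}) give
$$-C|\zeta|n^2-Cn\leq F_n(\zeta)\leq Cn .$$
By (\ref{crude}) again, $\Delta^{\Lambda(\zeta)}\geq c_0/2-C|\zeta|$ outside $\mc B$. So
$\P^{\Lambda(\zeta)}(\mc B)\geq1/2$ for small $\zeta$ and large $n$.

Restrict the integrals defining $F_n(\zeta\pm e_i/n)$ to $\mc B$, and apply Jensen's
inequality under $\P^{\Lambda(\zeta)}(\cdot|\mc B)$. The factors with exponent $\beta_j$ and
the densities of $\hat Q^\Lambda$ change by bounded factors. It remains to check that the
second difference of $\Delta^{\Lambda(\zeta)}(\gamma)$ is at most $C/n^2$ on $\mc B$.
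For $\mc E_\Lambda(u^{\gamma,\Lambda})$, use $u^{\gamma,\Lambda(\zeta)}$ as a test function at
$\zeta\pm e_i/n$. The first order terms cancel, so its second difference is at most
$C/n^2$. For $\min\mc E_\Lambda$, use (\ref{dual}) with $\eta=0$ and with the form $dx$ of the
quadratic differential at $\zeta$. The first order terms cancel again, so its second
difference is at least $-C/n^2$. In both cases the constant is controlled by the energy on
$K$, which is bounded by Lemma \ref{LA}. This proves the claim.

{\bf Averaging.} Let $g\geq0$ be smooth and compactly supported in the ball. Summation by
parts gives
$$\int gD_n^i=\int F_n(\zeta)\big(g(\zeta+e_i/n)+g(\zeta-e_i/n)-2g(\zeta)\big)\,d\zeta .$$
The bracket is $O(n^{-2})$. The functions $F_n/n^2$ are uniformly bounded, and tend to $0$
pointwise by Proposition \ref{apriori}. So $\int gD_n^i\to0$. The negative part of $D_n^i$ is
bounded and tends to $0$ pointwise. Hence $\int g|D_n^i|\to0$, and $\delta_n\to0$ in
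measure.

Suppose finally that $\delta_n(\zeta)\to0$. Write $Y=Y^0+\sum_i\alpha_iY_i'$, where $Y^0$ is
neutral and the $\alpha_i$ are the coordinates of $\tau(Y)$. By (\ref{var}), the second term
contributes a variance $O(\eps^2)+o(1)$. The first has a Gaussian limit, and
$\|P_\Gamma(Y-Y^0)\|=O(\eps)$. Let $\eps\to0$.
\end{proof}

\section{The case of one bundle}

It remains to describe the curves inside each $R_j$. Consider a $k$-bundle in
$\Sigma=\R\times(0,\pi)$, from $-\infty$ to $+\infty$, and let $N$ be its counting function.
For a component of the complement of some of the curves, let $\Phi$ be a conformal map onto
$\Sigma$ that fixes both ends. When all curves are removed, let $\Theta=\im\Phi/\pi\in(0,1)$.
Define
$$\Xi=N+\vartheta\,\Theta-(k+\vartheta)\,y/\pi .$$
We write $\langle f,\omega\rangle=\int f\omega$.

\begin{Prop}\label{bundle}
For bounded $\omega$ with compact support, $\E\langle\Xi,\omega\rangle=0$ and
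$\E\langle\Xi,\omega\rangle^2\leq\frac\kappa{2\pi}(\omega,G_\Sigma\omega)$. For
$\omega\in C_c^\infty(\Sigma)$, as $k\to\infty$, $\langle\Xi,\omega\rangle$ converges in law
to $\mc N(0,\frac\kappa{2\pi}(\omega,G_\Sigma\omega))$, and
$\langle\Theta,\omega\rangle\to\frac12\int\omega$ in probability.
\end{Prop}

\begin{proof}
{\bf One curve.} Remove the $i$-th curve $\gamma_i$ only. Let
$$V=(i-1+\vartheta)\,\frac{\im\Phi}\pi\ \text{ below }\gamma_i,\qquad
V=i+(k-i+\vartheta)\,\frac{\im\Phi}\pi\ \text{ above }\gamma_i,$$
and $V_0=(k+\vartheta)y/\pi$. Let $\Omega=\arg\Phi'$, with the branch that vanishes on the
straight side of each component. Let $\mathsf h$ and $\mathsf h_i$ be Dirichlet free fields
in $\Sigma$ and in $\Sigma\setminus\gamma_i$, with covariance $\kappa/2\pi$ times the Green
function. In these coordinates and with this normalization, the coupling of
$\SLE_\kappa(\rho_1;\rho_2)$ with the free field (\cite{D2}, \cite[Theorem 1.1]{MS1}) reads
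\begin{equation}\label{coupling}
(V-V_0)\pm\frac\vartheta\pi\,\Omega+\mathsf h_i\overset{\rm law}=\mathsf h,
\end{equation}
with the sign $+$. For $\kappa<4$, the curve is reversible \cite{MS2}, so its law is
invariant under $x\mapsto-x$. This reflection preserves $V$ and changes the sign of
$\Omega$. So (\ref{coupling}) holds with both signs; for $\kappa=4$ this is trivial. It
follows that $\langle V-V_0,\omega\rangle$ is centered, and that
\begin{equation}\label{mom}
\E\langle V-V_0,\omega\rangle^2+\frac{\vartheta^2}{\pi^2}\,\E\langle\Omega,\omega\rangle^2
=\frac\kappa{2\pi}\,\E\big(\omega,(G_\Sigma-G_{\Sigma\setminus\gamma_i})\omega\big).
\end{equation}
As $V$ is bounded, the resulting inequality for $V$ extends to integrable $\omega$ for which
$|\omega|$ has finite energy.

Now remove the curves one at a time, repeating the construction in each component. We get a
martingale from $V_0$ to $N+\vartheta\Theta$, and the bounds on its increments telescope.
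This proves the first assertion.

{\bf The curve is almost straight.} Let $i/k\to\sigma\in(0,1)$, and take a point with
$y<\sigma\pi$. Let $z$ be its image in $\H$ under the exponential map. Let $\nu_\pm(t)$ be
the harmonic measures of $\R_\pm$ seen from $z$, in the complement of the curve up to time
$t$. Let $Z=g_t(z)-W_t$, and let $\delta_t$ be the distance from $W_t$ to the right force
point. The local martingale underlying (\ref{coupling}) is, up to a constant factor,
$$(i-1)\,\nu_+-(k-i)\,\nu_--\frac\vartheta\pi\arg g_t'(z)+O(1).$$
Its bracket and the variation of $\arg g_t'(z)$ are both at most $C\int\im Z/|Z|^3\,dt$.

Loewner's equation gives $-\pi\,d\nu_+=2\im Z\,dt/(\delta_t|Z|^2)$. As long as
$\nu_+\geq\eps$, we have $|Z|\geq c_\eps\delta_t$. Up to that time the above integral is
therefore bounded, uniformly in $k$. By Doob's inequality, $\sigma\nu_+-(1-\sigma)\nu_-$
stays within $o(1)$ of its initial value $\sigma-y/\pi>0$, with high probability. If $\eps$
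is half this value, then $\nu_+$ never reaches $\eps$.

By the Beurling estimate, $\gamma_i$ then avoids a fixed ball around $z$. Letting
$t\to\infty$ gives $\im\Phi\to y/\sigma$. The same argument applies above the line
$y=\sigma\pi$. Thus, off this line and locally uniformly in probability, $\Phi$ converges to
an affine map, up to a translation.

Consequently $\Omega$ is close to an element of $2\pi\mathbb Z$, which is constant on any
fixed box off the line. If $\vartheta>0$, apply (\ref{mom}) to the uniform probability
density on a box of large length $\ell$. Its Green energy is $O(1/\ell)$. So this constant
is zero with probability tending to 1, and $\vartheta\Omega\to0$.

{\bf Convergence.} Let $\omega$ vanish near the line. Taking characteristic functions in
(\ref{coupling}), we see that $\langle V-V_0,\omega\rangle$ has a Gaussian limit, with
covariance $\frac\kappa{2\pi}(G_\Sigma-G_{\Sigma\setminus\{y=\sigma\pi\}})$.

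We iterate this with $\sigma=1/2$, until $\Sigma$ is divided into $2^p$ substrips. Let $G_p$
be the Green function of their union. Suppose first that $\omega$ vanishes near the
dividing lines. At each step the transported test functions converge, and the bundles in
different components are conditionally independent. So the martingale at level $p$ has a
Gaussian limit with covariance $\frac\kappa{2\pi}(G_\Sigma-G_p)$. The conditional variance of
the remainder is at most $\frac\kappa{2\pi}(\omega,G_p\omega)+o(1)=O(4^{-p})+o(1)$. The
variance bound allows us to approximate a general $\omega$ in $L^2$ by such functions.
Letting $p\to\infty$ gives the limit of $\langle\Xi,\omega\rangle$.

Finally, condition on the curves of level $p$. The field $\Theta$ is bounded, and is
independent in different components. So the conditional variance of
$\langle\Theta,\omega\rangle$ is $O(2^{-p})+o(1)$. In each component, the reflection
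$y\mapsto\pi-y$ of the uniformized strip sends $\Theta$ to $1-\Theta$ in law. Since $\omega$
varies by $O(2^{-p})$ across a substrip, the conditional mean is
$\frac12\int\omega+O(2^{-p})+o(1)$. This proves the last assertion.
\end{proof}

\section{Fluctuations of commuting SLEs}

We return to the general model. Let $N=N_j$ on $S_j$, and let
$\mc T=C_c^\infty(\bigcup_jS_j)$.

\begin{Thm}\label{main}
Let $\kappa\in(0,4]$. Fix a planar link pattern in which any two thick links are separated
by a thin one, and multiplicities $k_j=nt_j+O(1)$. For $\z\in\mc M$ and $\omega\in\mc T$,
consider the statement
\begin{equation}\label{clt}
\langle N-\E N,\omega\rangle\longrightarrow
\mc N\Big(0,\ \frac\kappa{2\pi}\,(\omega,G\omega)\Big)\quad\text{in law.}
\end{equation}
\begin{enumerate}
\item For every $\z$, (\ref{clt}) holds for all $\omega$ in a subspace of $\mc T$ of
codimension at most $d$.
\item There are functions $\delta_n$ on $\mc M$, tending to $0$ in Lebesgue measure on
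compact sets, such that (\ref{clt}) holds for all $\omega\in\mc T$ along any sequence of
integers for which $\delta_n(\z)\to0$.
\end{enumerate}
In particular, every sequence of integers has a subsequence along which, for almost every
$\z$, the field $N-\E N$ converges in finite-dimensional distributions to the twisted free
field with covariance $\frac\kappa{2\pi}G$.
\end{Thm}

\begin{proof}
We have $N=O(n)$ and $\P(\mc G)\geq1-e^{-n}$, so we may condition on $\mc G$. Then, for large
$n$, the part of the support of $\omega$ in $S_j$ lies in $R_j$.

Let $\Phi_j$ map $R_j$ onto $\Sigma$, and let $\omega_j^\gamma$ be the image under $\Phi_j$
of the measure $\omega|_{S_j}$. By Lemma \ref{rigid}, we can normalize $\Phi_j$ so that it
converges smoothly to $\pi w/t_j$ near the support of $\omega$. Then $\omega_j^\gamma$
converges uniformly to a deterministic test function. The images of the bundles are
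independent bundles in $\Sigma$, independent of $\gamma$. With the notations of the previous
section,
$$\langle N,\omega\rangle=\sum_j\Big(\frac{k_j+\vartheta}{t_j}\int_{S_j}u_j^\gamma\,\omega
+\langle\Xi_j,\omega_j^\gamma\rangle-\vartheta\langle\Theta_j,\omega_j^\gamma\rangle\Big).$$

Since $(k_j+\vartheta)/t_j=n+O(1)$, the first terms add up to
$\langle\varphi,\omega\rangle$, a deterministic constant and $o(1)$. By Proposition
\ref{bundle}, the last terms converge to constants. By the same proposition, the middle
terms have bounded variance, and their sum converges to a centered Gaussian variable with
variance $\frac\kappa{2\pi}(\omega,G_S\omega)$, independent of $\gamma$ in the limit.

We can write $\omega=-\dv Y$, where $Y$ has admissible support and depends linearly on
$\omega$. The total flux of $Y$ in each strip leaves through the circle, in one of the
ends. There $\varphi$ vanishes, as do the elements of $\mc H$. Hence
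$$\langle\varphi,\omega\rangle=\int Y\cdot\nabla\varphi,\qquad
\|P_\Gamma Y\|^2=(\omega,G_\Gamma\omega).$$
Proposition \ref{generic} gives the Gaussian limit of this term. It applies along the full
sequence if $\tau(Y)=0$, which amounts to at most $d$ linear conditions on $\omega$. It
applies to all $\omega$ if $\delta_n(\z)\to0$.

The variances add up to $\frac\kappa{2\pi}(\omega,G\omega)$, because $G=G_S+G_\Gamma$. All
the terms are bounded in $L^2$ after centering, so we may center by the expectation. This
proves (1) and (2). The last assertion follows by extracting a subsequence along which
$\delta_n\to0$ almost everywhere, and by linearity in $\omega$.
\end{proof}

The proof makes no assumption on the orders of the zeros of $q$. Three questions are left
open. The first is whether $\delta_n(\z)\to0$ at every $\z$. The second is the extension to
$4<\kappa<8$. The third is the case where all the curves have distinct endpoints, in which
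the dimension of $\mc M$ grows with $n$.

\end{document}
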